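\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title{Gleason's theorem via partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study measures on projections by differentiating them along the orbits of the unitary group. This solves the Mackey--Gleason problem for unital $C^*$-algebras of real rank zero without representations of dimension one or two: every bounded measure is linear up to a difference of quasitraces, and hence linear if the algebra is exact or properly infinite. The method also computes the space of continuous Lie quasi-states on simple Lie algebras.
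\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gleason \cite{Gl} discovered that a countably additive probability measure on the projections of a separable Hilbert space of dimension at least three comes from a linear functional. The Mackey--Gleason problem asks how far this phenomenon extends. Let $A$ be a unital $C^*$-algebra and $P(A)$ its set of projections. By a \emph{measure} on $A$ we mean a bounded function $\mu\colon P(A)\to\R$ such that $\mu(p+q)=\mu(p)+\mu(q)$ whenever $pq=0$. It is \emph{linear} if it extends to a bounded linear functional. The work of Christensen \cite{Ch}, Yeadon \cite{Ye1,Ye2}, and Bunce and Wright \cite{BW1} shows that all measures on a von Neumann algebra without summand of type $\mathrm{I}_2$ are linear. A companion problem, studied by Aarnes \cite{Aa1}, concerns \emph{quasi-linear functionals}. These are the functions $\zeta\colon A_\sa\to\R$ that are bounded on the unit ball and linear on $C^*(a,1)_\sa$ for every $a\in A_\sa$. The positive normalized ones are called quasi-states.

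Outside the class of von Neumann algebras much less is known. Bunce and Wright \cite{BW2} showed that, in the absence of quotients isomorphic to $M_2(\C)$, a quasi-linear functional is linear if and only if it is uniformly weakly continuous on the unit ball. Hamhalter \cite{Ham} extended Gleason's theorem to finite homogeneous $AW^*$-algebras of type~I. Two difficulties stand in the way of a general result. The first is a possible shortage of projections, which leads to nonlinear quasi-states even on commutative algebras \cite{Aa2}. It disappears for algebras of \emph{real rank zero} \cite{BP}, in which the self-adjoint elements with finite spectrum are dense. This class contains all $AW^*$-algebras and all purely infinite simple $C^*$-algebras.

The second difficulty is posed by \emph{quasitraces} \cite{BHa}. These are the functions $\tau\colon A_\sa\to\R$ that are linear on abelian subalgebras, satisfy $\tau(x^*x)=\tau(xx^*)\geq0$, and extend to $M_2(A)$ with the same properties. We do not normalize them. Their linearity is the subject of a well-known question of Kaplansky, which Haagerup \cite{Ha2} answered positively for exact algebras.

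\smallskip

The purpose of this article is to show that, in real rank zero, quasitraces account for all nonlinearity.

\begin{theorem}\label{Main}
Let $A$ be a unital $C^*$-algebra of real rank zero that has no irreducible representation of dimension one or two. Then every measure on $A$ is the restriction of a function
\[
\omega+\tau_+-\tau_-,
\]
where $\omega$ is a bounded hermitian functional and $\tau_\pm$ are quasitraces. Every quasi-linear functional on $A$ is equal to such a function.
\end{theorem}

\begin{corollary}\label{Cor}
For $A$ as in Theorem \ref{Main} the following are equivalent.
\begin{enumerate}
\item[(i)] Every measure on $A$ is linear.
\item[(ii)] Every quasi-linear functional on $A$ is linear.
\item[(iii)] Every quasitrace on $A$ is linear.
\end{enumerate}
These conditions hold if $A$ is exact, and also if $A$ is properly infinite.
\end{corollary}

Thus Gleason's theorem holds for all infinite-dimensional simple unital exact $C^*$-algebras of real rank zero, for all unital purely infinite simple $C^*$-algebras, and for all properly infinite $AW^*$-algebras. For an $AW^*$-algebra of type $\mathrm{II}_1$ it is equivalent to the linearity of quasitraces on that algebra. To our knowledge these questions were open. No continuity is assumed, and the only case of Gleason's theorem that we use is that of matrix algebras. Neither of the two excluded dimensions can be admitted in general (Example \ref{Ex}). Algebras of positive real rank are not treated here.

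\smallskip

The principle behind Theorem \ref{Main} is that a quasi-linear functional becomes invariant under inner automorphisms once a suitable linear functional is subtracted. This makes sense for Lie algebras as well. Following Entov and Polterovich \cite{EP}, a \emph{Lie quasi-state} on a real Lie algebra $\fg$ is a function that is linear on every abelian subalgebra. Let $Q(\fg)$ be the space of continuous Lie quasi-states modulo $\fg^*$. Gleason's theorem gives $Q(\mathfrak{su}(n))=0$ for $n\geq3$. It is proved in \cite{EP} that $\dim Q(\mathfrak{sp}(2n,\R))=1$ for $n\geq3$, the case $n=2$ being left open. Invariant Lie quasi-states on reductive Lie algebras were studied by Bj\"orklund and Hartnick \cite{BH}. We determine the dimension of $Q(\fg)$ for every simple, and hence every semisimple, Lie algebra.

\begin{theorem}\label{Lie}
Let $\fg$ be a simple real Lie algebra. If $\fg$ has real rank one, or is isomorphic to $\mathfrak{su}(2)$ or $\mathfrak{sl}(3,\R)$, then $Q(\fg)$ is infinite-dimensional. In all other cases every continuous Lie quasi-state is the sum of a linear and an invariant one, and $\dim Q(\fg)$ equals $1$ if $\fg$ is of Hermitian type and $0$ otherwise.
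\end{theorem}

Our method is borrowed from the construction of bounded primitives by Hartnick and Ott \cite{HO}. They look for an invariant element in an affine space of functions. Having gained smoothness along orbits, they express invariance by linear first order equations for the fundamental vector fields, which they integrate along characteristic curves. We apply this scheme to the affine space of all measures that differ from a given one by a linear functional. Since the unitary group of $A$ carries no Haar measure in general, the regularity must come from another source. We obtain it from matrix subalgebras, using the device of isoclinic projections known from the von Neumann case \cite{Ch,Ye1}. The invariant element is then supplied by a fixed point theorem of Bader, Gelander and Monod \cite{BGM}. The steps are listed in Section \ref{Strategy}. For Theorem \ref{Lie} we can smooth by integration and use the Frobenius integrability condition, as in \cite{HO}.

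\section{Measures on projections}\label{SecMeasures}

Until the end of Section \ref{SecInvariant}, $A$ is as in Theorem \ref{Main}, and $\mu$ is a measure on $A$ with $|\mu|\leq1$. We write $u.p=upu^*$ for the action of the unitary group, and $U_0$ for the identity component of that group.

\subsection{Real rank zero}

We write $p\precsim q$ if $p$ is Murray--von Neumann equivalent to a subprojection of $q$. Let $V(A)$ be the monoid of equivalence classes $[p]$ of projections in matrix algebras over $A$, with its algebraic preorder. Two standard facts will be used repeatedly. Every corner $pAp$ has real rank zero \cite{BP}. The monoid $V(A)$ has the \emph{refinement property} \cite{Zh,AP}: if $\sum_i x_i=\sum_j y_j$, then there are $z_{ij}$ with $x_i=\sum_jz_{ij}$ and $y_j=\sum_iz_{ij}$.

Call $x\in fAe$ \emph{elementary} if it is a finite sum $\sum_j\theta_jy_j$, where $\theta_j>0$ and the $y_j\in fAe$ are partial isometries with mutually orthogonal initial projections and mutually orthogonal final projections. If $e$ and $f$ are orthogonal, then $e$, $f$ and such an $x$ lie in a finite-dimensional subalgebra.

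\begin{lemma}\label{Cut}
Let $e,f,p$ be projections.
\begin{enumerate}
\item[(i)] If $a\in(pAp)_\sa$ and $s<t$, then $p$ is a sum $p'+p''$ of projections with $p'ap'\geq sp'$ and $p''ap''\leq tp''$.
\item[(ii)] The elementary elements are dense in $fAe$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $b\in(pAp)_\sa$ with finite spectrum and $\|a-b\|\leq(t-s)/2$. Let $p'$ be its spectral projection in $pAp$ for $[(s+t)/2,\infty)$.

For (ii), let $x\in fAe$ and $\varepsilon>0$. Applying (i) to $x^*x$, we find a projection $g\leq e$ such that $\|x-xg\|\leq\varepsilon$ and $|xg|$ is invertible in $gAg$. Then $xg=y|xg|$ for a partial isometry $y\in fAe$ with $y^*y=g$. Now approximate $|xg|$ by a positive element of $gAg$ with finite spectrum.
\end{proof}

For $x\in(1-e)Ae$ we put $u_x=\exp(x-x^*)\in U_0$. The next lemma describes the relative position of two projections.

\begin{lemma}[Angles]\label{Angles}
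Let $e,p$ be projections such that $pep$ is invertible in $pAp$. Then there are a projection $e'\leq e$ and an element $x\in(1-e)Ae'$ with $\|x\|<\pi/2$ and $p=u_x.e'$. If $\|e-p\|<1$, then $e'=e$ and $e(1-p)e=\sin^2|x|$.
\end{lemma}

\begin{proof}
Put $k=pep$ and $w=k^{-1/2}e$, the inverse being taken in $pAp$. Then $ww^*=p$ and $e'=w^*w\leq e$. The element $ew=w^*k^{1/2}w$ is a positive invertible contraction in $e'Ae'$. So $ew=\cos\Theta$ for some $\Theta\geq0$ in $e'Ae'$ with $\|\Theta\|<\pi/2$. The element $s=(1-e)w$ satisfies $s^*s=\sin^2\Theta$. Set $x=s\cdot(\Theta/\sin\Theta)$, so that $|x|=\Theta$. The exponential series gives
\[
u_xe'=\cos\Theta+x\cdot(\sin\Theta/\Theta)=w,
\]
whence $u_x.e'=p$. Moreover $epe=\cos^2\Theta\in e'Ae'$. If $\|e-p\|<1$, this element is invertible in $eAe$, and therefore $e'=e$.
\end{proof}

The assumption on the representations of $A$ enters only through the following lemma.

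\begin{lemma}\label{Room}
\begin{enumerate}
\item[(i)] There is an integer $m$ such that every projection is a sum of $m$ projections $p_j$ with $2[p_j]\leq[1-p_j]$.
\item[(ii)] Let $v$ be a partial isometry such that $p=v^*v$ is orthogonal to $vv^*$. Then $p$ is a finite sum of projections $r$ with $r\precsim1-r-vrv^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a projection $r$ \emph{small} if $3[r]\leq[1]$. We first show that no irreducible representation $\pi$ annihilates all small projections. Since $\dim\pi\geq3$, Kadison's transitivity theorem gives $a\in A_\sa$ such that $\pi(a)$ has at least three spectral values. We may take $a$ with finite spectrum, and so obtain orthogonal projections $r_1,r_2,r_3$ outside $\ker\pi$. By irreducibility and Lemma \ref{Cut}\,(ii) there is a partial isometry $y\in r_2Ar_1$ with $\pi(y)\neq0$. Likewise there is a partial isometry $y'\in r_3Ay^*y$ with $\pi(y')\neq0$. The projection $y'^*y'$ has a copy under each $r_i$, so it is small.

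Thus the small projections generate $A$ as an ideal, and $[1]$ is dominated by a sum of finitely many, say $m_0$, classes of small projections. By refinement, every projection is a sum of $m_0$ small projections.

Next we observe the following.
\begin{equation}\label{Split}
\text{If }p\leq q\text{ and }n[p]\leq[q],\text{ then }p=\sum_{i=0}^np_i\text{ with }(n-1)[p]\leq[q-p_i].
\end{equation}
Indeed, write $[p]+[q-p]=z+n[p]$ and refine. We get $p=\sum_{i=0}^np_i$ and $q-p=\sum_{i=0}^nq_i$ with $[p_k+q_k]=[p]$ for $1\leq k\leq n$. The projection $q-p_i$ dominates $p_k+q_k$ for all $k\neq i$.

Applying \eqref{Split} to small projections, with $n=3$ and $q=1$, proves (i) with $m=4m_0$. In (ii) we may therefore assume $2[p]\leq[1-p]$. Then \eqref{Split}, applied to $vv^*\leq1-p$ with $n=2$, gives $vv^*=p'_0+p'_1+p'_2$ with $[p]\leq[1-p-p'_i]$. The projections $r=v^*p'_iv$ are as required.
\end{proof}

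\subsection{Finite-dimensional subalgebras}

We always adjoin the unit of $A$ to a finite-dimensional $C^*$-subalgebra.

\begin{proposition}\label{Finite}
On every finite-dimensional $C^*$-subalgebra $B\subset A$, the measure $\mu$ is the restriction of a hermitian functional $\omega_B$ with $\|\omega_B\|\leq2$.
\end{proposition}

\begin{proof}
It suffices to treat each summand $M_n(\C)$ of $B$. The case $n=1$ is trivial. For $n\geq3$, the sum of $\mu$ and the rank function is nonnegative, and Gleason's theorem \cite{Gl} applies.

A summand $M_2(\C)$ is generated by a partial isometry $v$ as in Lemma \ref{Room}\,(ii). Its inclusion into $A$ is the orthogonal sum of the embeddings of $M_2(\C)$ determined by the partial isometries $vr$. Since $r\precsim1-r-vrv^*$, each of these extends to an embedding of $M_3(\C)$. So $\mu$ is linear on each of them, and hence on their sum.

Finally, every self-adjoint contraction in $B$ is a convex combination of elements $p-(1-p)$ with $p\in P(B)$. This gives the bound.
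\end{proof}

Let $E$ be the real Banach space of bounded hermitian functionals on $A$. The last argument and real rank zero show that
\begin{equation}\label{Norms}
\sup_{P(A)}|\omega|\leq\|\omega\|\leq2\sup_{P(A)}|\omega|\qquad(\omega\in E).
\end{equation}
We may thus regard $E$ as a closed subspace of the space of measures with the supremum norm.

\subsection{Strategy of proof}\label{Strategy}

The proof of Theorem \ref{Main} has three parts.
\begin{enumerate}
\item In Section \ref{SecPDE} we prove that $\mu$ is differentiable along orbits, and that it satisfies a system of linear first order equations whose right-hand sides lie in $E$.
\item In Section \ref{SecPrimitive} we integrate this system to a bounded cocycle $U_0\to E$. A primitive of the cocycle yields $\omega\in E$ such that $\mu-\omega$ is invariant.
\item In Section \ref{SecInvariant} we identify invariant measures with differences of quasitraces.
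\end{enumerate}

\section{Partial differential equations}\label{SecPDE}

\subsection{Continuity along orbits}

\begin{proposition}[Lipschitz estimate]\label{Lip}
There is a constant $C$ such that
\[
|\mu(u.p)-\mu(v.p)|\leq C\|u-v\|
\]
for all projections $p$ and all unitaries $u,v$.
\end{proposition}

Call two projections $p,q$ \emph{isoclinic} if $pqp=\lambda p$ and $qpq=\lambda q$ for a scalar $\lambda$. They then generate a finite-dimensional algebra, so Proposition \ref{Finite} gives
\begin{equation}\label{Iso}
|\mu(p)-\mu(q)|\leq2\|p-q\|.
\end{equation}
We deduce the proposition from a lemma that joins nearby projections by three isoclinic steps.

\begin{lemma}\label{Chain}
If $p\precsim1-p$, then $|\mu(p)-\mu(q)|\leq22\|p-q\|$ for every projection $q$.
\end{lemma}

\begin{proof}
Put $\delta=\|p-q\|$. Since $|\mu|\leq1$, we may assume $0<\delta\leq1/5$. Choose a partial isometry $y_0$ with $y_0^*y_0=p$ and $py_0=0$. Let $e$ be the final projection of $\sqrt{1-4\delta^2}\,p+2\delta y_0$. Then $p$ and $e$ are isoclinic and $\|p-e\|=2\delta$. In a faithful representation, each vector $\xi$ in the range of $e$ satisfies $\|(1-p)\xi\|=2\delta\|\xi\|$, and hence $\|(1-q)\xi\|\geq\delta\|\xi\|$. Thus
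\[
\delta^2e\leq e(1-q)e\leq9\delta^2e,\qquad\|e-q\|\leq3\delta.
\]
Define $\beta\in(0,\pi/4)$ by $\sin\beta=3\delta$. By Lemma \ref{Angles} we have $q=u_x.e$, where $\Theta=|x|$ is invertible in $eAe$ and $\Theta\leq\beta e$. So $x=y\Theta$ with $y^*y=e$ and $ey=0$, and $q$ is the final projection of $w=\cos\Theta+y\sin\Theta$.

Using the functional calculus in $eAe$, put
\[
\Phi=\arccos\Bigl(\frac{\tan\Theta}{\tan2\beta}\Bigr),\qquad z=\cos\beta\cdot e+\sin\beta\cdot y\exp(i\Phi).
\]
Then $z^*z=e$. The projection $r=zz^*$ is isoclinic to $e$, and $\|e-r\|=3\delta$. The element $w^*z=\cos\beta\cos\Theta+\sin\beta\sin\Theta\exp(i\Phi)$ is normal, and
\[
|w^*z|^2=\cos^2\beta\cos^2\Theta+\sin^2\beta\sin^2\Theta+\cos2\beta\sin^2\Theta=\cos^2\beta\cdot e.
\]
Hence $r$ is isoclinic to $q$ as well, and $\|r-q\|\leq6\delta$. Applying \eqref{Iso} along the chain $p,e,r,q$ gives the bound $4\delta+6\delta+12\delta$.
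\end{proof}

\begin{proof}[Proof of Proposition \ref{Lip}]
Write $p=\sum_{j=1}^mp_j$ as in Lemma \ref{Room}\,(i). Apply Lemma \ref{Chain} to the pairs $u.p_j$, $v.p_j$ and add. This gives the claim with $C=44m$.
\end{proof}

\subsection{Differentiability along orbits}

\begin{proposition}\label{Diff}
Let $e$ be a projection. The limit
\[
D_e(x)=\lim_{t\to0}\frac{\mu(u_{tx}.e)-\mu(e)}{t}
\]
exists for all $x\in(1-e)Ae$, and $D_e$ is a bounded real-linear functional. If $e$ and $x$ lie in a finite-dimensional subalgebra $B$, then $D_e(x)=\omega_B(x+x^*)$.
\end{proposition}

\begin{proof}
Denote the difference quotient by $\Delta_t(x)$. We have $\|x-x^*\|=\|x\|$ and $[x-x^*,e]=x+x^*$. Taylor's formula therefore gives
\[
\|u_{tx}.e-e-t(x+x^*)\|\leq2t^2\|x\|^2.
\]
If $e,x\in B$, it follows that $|\Delta_t(x)-\omega_B(x+x^*)|\leq4|t|\|x\|^2$. This proves the last assertion. It also shows that
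\[
|\Delta_t(x)-\Delta_s(x)|\leq4(|t|+|s|)\|x\|^2
\]
for elementary $x$. By Proposition \ref{Lip} we have $|\Delta_t(x)-\Delta_t(x')|\leq C\|x-x'\|$, so Lemma \ref{Cut}\,(ii) extends this inequality to all $x\in(1-e)Ae$. Hence $D_e(x)$ exists, is homogeneous in $x$, and satisfies $|D_e(x)|\leq C\|x\|$ as well as
\begin{equation}\label{Taylor}
|\mu(u_{tx}.e)-\mu(e)-tD_e(x)|\leq4t^2\|x\|^2.
\end{equation}

It remains to prove additivity. Let $v$ be unitary. Comparing \eqref{Taylor} for $(e,x)$ and for $(v.e,vxv^*)$, and using Proposition \ref{Lip}, we get
\[
|D_{v.e}(vxv^*)-D_e(x)|\leq8s\|x\|^2+2C\|v-1\|/s
\]
for every $s>0$. So the left-hand side tends to zero as $v\to1$. Now let $x,x'\in(1-e)Ae$ and put $v=u_{tx'}$. Then $u_{t(x+x')}=vu_{tx}+O(t^2)$, and therefore
\begin{align*}
\mu(u_{t(x+x')}.e)&=\mu(vu_{tx}.e)+O(t^2)\\
&=\mu(v.e)+tD_{v.e}(vxv^*)+O(t^2)\\
&=\mu(e)+tD_e(x')+tD_e(x)+o(t).\qedhere
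\end{align*}
\end{proof}

\subsection{Fundamental vector fields}

A projection $e$ plays two roles. It is a point of $P(A)$, and it generates a flow $p\mapsto\exp(ite).p$ on $P(A)$. We denote by
\[
(L_e\mu)(p)=\frac{d}{dt}\Big|_{t=0}\mu(\exp(ite).p)
\]
the derivative along this flow. The next proposition exchanges the two roles: the derivative at $p$ along the flow of $e$ is expressed by the differential of $\mu$ at $e$, and consequently depends linearly on $p$. Define $\lambda_e\in E$ by
\[
\lambda_e(a)=D_e\bigl(-i(1-e)ae\bigr)\qquad(a\in A_\sa).
\]

\begin{proposition}[Differential equations]\label{PDE}
The measure $\mu$ satisfies the system
\begin{equation}\label{System}
L_e\mu=\lambda_e\qquad(e\in P(A)).
\end{equation}
More precisely, for all projections $e,p$ and all $t\in\R$,
\begin{equation}\label{Integrated}
\mu(\exp(ite).p)-\mu(p)=\int_0^t\lambda_e(\exp(ise).p)\,ds.
\end{equation}
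\end{proposition}

\begin{proof}
Suppose first that $e$ and $p$ lie in a finite-dimensional subalgebra $B$. For $a\in B_\sa$ we have $i[e,a]=x+x^*$ with $x=-i(1-e)ae\in B$. Thus $\lambda_e(a)=\omega_B(i[e,a])$ by Proposition \ref{Diff}, and \eqref{Integrated} follows by differentiating $\omega_B(\exp(ite).p)$.

Suppose next that $pep$ is invertible in $pAp$. Write $p=u_x.e'$ as in Lemma \ref{Angles}, and choose elementary elements $x_n\in(1-e)Ae'$ converging to $x$. Then $e$, $e'$ and $x_n$ lie in a finite-dimensional subalgebra, so \eqref{Integrated} holds for $u_{x_n}.e'$. By Proposition \ref{Lip} it holds for $p$. If instead $p(1-e)p$ is invertible in $pAp$, the same argument applies, with Lemma \ref{Angles} used for $1-e$.

By Lemma \ref{Cut}\,(i), applied to $a=pep$ with $s=1/3$ and $t=2/3$, every projection $p$ is the sum of one projection of each of these two kinds. Both sides of \eqref{Integrated} are additive in $p$.
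\end{proof}

\section{Construction of a primitive}\label{SecPrimitive}

\subsection{Integration along characteristics}

For a measure $\nu$ and a unitary $u$, put $\nu^u(p)=\nu(u.p)$. The failure of $\mu$ to be invariant is recorded by $c(u)=\mu^u-\mu$. This satisfies the cocycle identity
\begin{equation}\label{Cocycle}
c(uv)=c(u)^v+c(v).
\end{equation}

\begin{proposition}\label{Values}
For every $u\in U_0$ we have $c(u)\in E$ and $\|c(u)\|\leq4$.
\end{proposition}

\begin{proof}
The set $H$ of all unitaries $u$ with $c(u)\in E$ is a subgroup by \eqref{Cocycle}. It is closed by Proposition \ref{Lip} and \eqref{Norms}. Formula \eqref{Integrated}, which is the solution of \eqref{System} along its characteristic curves, says that
\[
c(\exp(ite))=\int_0^t\lambda_e^{\exp(ise)}\,ds\in E.
\]
Hence $H$ contains $\exp(ia)$ for every $a\in A_\sa$ with finite spectrum, and by density for every $a\in A_\sa$. These elements generate $U_0$. The bound follows from $|c(u)|\leq2$ and \eqref{Norms}.
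\end{proof}

\subsection{The fixed point problem}

We now look for a solution of \eqref{System} inside $E$. Recall that the predual of a von Neumann algebra, and in particular $A^*$, is an $L$-embedded Banach space.

\begin{theorem}[{\cite[Thm.\,A]{BGM}}]\label{Fixed}
Let $S$ be a nonempty bounded subset of an $L$-embedded Banach space. Then some point of the space is fixed by all isometries that preserve $S$.
\end{theorem}

This theorem contains Haagerup's result \cite{Ha1} that bounded derivations $A\to A^*$ are inner. We use it for a cocycle that is not known in advance to come from a linear functional.

\begin{proposition}[Primitive]\label{Primitive}
There exists $\omega\in E$ such that $\mu-\omega$ is invariant under $U_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{Values}, the formula $T_u\varphi=\varphi(u\cdot u^*)+c(u)$ defines an affine isometry of $A^*$ for each $u\in U_0$. By \eqref{Cocycle}, these isometries preserve the bounded set $c(U_0)$. Theorem \ref{Fixed} provides a common fixed point $\varphi$. Since each $c(u)$ is hermitian, we may replace $\varphi$ by its hermitian part. The equation $T_u\varphi=\varphi$ reads $(\mu+\varphi)^u=\mu+\varphi$, so we take $\omega=-\varphi$.
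\end{proof}

\section{Invariant measures}\label{SecInvariant}

\subsection{Quasitraces}

\begin{proposition}\label{Quasi}
Every $U_0$-invariant measure $\nu$ is the restriction of a difference of two quasitraces.
\end{proposition}

We first pass from unitary conjugacy to equivalence.

\begin{lemma}\label{Equiv}
If $\nu$ is $U_0$-invariant and $[p]=[q]$, then $\nu(p)=\nu(q)$.
\end{lemma}

\begin{proof}
Let $v^*v=p$ and $vv^*=q$. If $p$ and $q$ are orthogonal, then $q=u_{\pi v/2}.p$ and we are done. In general, Lemma \ref{Room}\,(i) allows us to assume $p\precsim1-p$. Two equivalent subprojections of $p$ then have a common copy under $1-p$, so $\nu$ takes the same value on them.

By Lemmas \ref{Cut}\,(i) and \ref{Angles} we can write $q=q'+q''$, where $q'$ is $U_0$-conjugate to some $r'\leq p$ and $q''$ is $U_0$-conjugate to some $r''\leq1-p$. The preceding two observations give $\nu(r')=\nu(v^*q'v)$ and $\nu(r'')=\nu(v^*q''v)$. Adding these equations proves the lemma.
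\end{proof}

\begin{proof}[Proof of Proposition \ref{Quasi}]
Put $\nu_+(p)=\sup\{\nu(q)\mid q\leq p\}$. This function is bounded and nonnegative, and it depends only on $[p]$ by Lemma \ref{Equiv}. Let $p_1,p_2$ be orthogonal. Clearly $\nu_+(p_1+p_2)\geq\nu_+(p_1)+\nu_+(p_2)$. By refinement, every $q\leq p_1+p_2$ is a sum $q_1+q_2$ with $q_i\precsim p_i$, which gives the opposite inequality. Thus $\nu_+$ and $\nu_-=\nu_+-\nu$ are nonnegative measures that are constant on equivalence classes.

Again by refinement, every element of $V(A)$ is a sum $\sum_i[p_i]$ with $p_i\in P(A)$, and $\sum_i\nu_\pm(p_i)$ does not depend on the chosen decomposition. So $\nu_\pm$ induces a positive homomorphism $K_0(A)\to\R$, which is zero or a multiple of a state. By a theorem of Blackadar and R{\o}rdam \cite{BR}, every state on the $K_0$-group of a unital $C^*$-algebra is induced by a quasitrace.
\end{proof}

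\subsection{Quasi-linear functionals}

A quasi-linear functional restricts to a measure, because orthogonal projections $p,q$ are functions of $p+2q$. It is determined by this measure.

\begin{lemma}\label{Determined}
A quasi-linear functional $\zeta$ that vanishes on $P(A)$ is zero.
\end{lemma}

\begin{proof}
We may assume that $|\zeta|\leq1$ on the unit ball, and it suffices to consider $\zeta(a)$ for $0\leq a\leq1$. Fix $N\geq2$, and put $t_j=j/N$ and $\eta=1/(3N)$. Brown's interpolation theorem \cite{Br} states that, for orthogonal closed projections $e,f\in A^{**}$, there is a projection $p\in A$ with $e\leq p\leq1-f$. So there are $p_1,\dots,p_{N-1}\in P(A)$ with
\[
1_{[t_j+\eta,1]}(a)\leq p_j\leq1_{(t_j-\eta,1]}(a).
\]
They form a decreasing sequence. The element $b=\frac1N\sum_jp_j$ has finite spectrum, so $\zeta(b)=0$, and it satisfies $\|a-b\|\leq2/N$.

Choose a continuous $g\colon[0,1]\to[0,1]$ with $|g(t)-t|\leq1/N$ that is constant on each interval $[t_j-\eta,t_j+\eta]$. Then $g(a)$ commutes with all $p_j$. Hence $g(a)$ and $b$ are both continuous functions of $g(a)+2Nb$. It follows that
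\[
|\zeta(a)|\leq|\zeta(a-g(a))|+|\zeta(g(a)-b)|\leq4/N.\qedhere
\]
\end{proof}

Theorem \ref{Main} is the combination of Propositions \ref{Primitive} and \ref{Quasi} with Lemma \ref{Determined}.

\begin{proof}[Proof of Corollary \ref{Cor}]
Lemma \ref{Determined} shows that (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (i) by Theorem \ref{Main}. For exact $A$, condition (iii) is Haagerup's theorem \cite{Ha2}. If $A$ is properly infinite, then every quasitrace satisfies $2\tau(1)\leq\tau(1)$ and hence vanishes.
\end{proof}

\begin{example}\label{Ex}
The measures described by Theorem \ref{Main} are norm continuous. The algebra $M_2(\C)$ has discontinuous measures, since additivity only relates the values at $p$ and $1-p$.

Characters cause the same problem. Let $A$ be generated by the compact operators, the identity, and a projection $e$ of infinite rank and corank. This is an AF algebra without irreducible representations of dimension two. Modulo compact operators, each projection $p\in A$ equals $0$, $1$, $e$ or $1-e$. Put $\mu(p)=0$ in the first case and $\mu(p)=1$ in the second. In the third case put $\mu(p)=1$ if $p-e$ has finite rank, and $\mu(p)=0$ otherwise. In the fourth put $\mu(p)=1-\mu(1-p)$. If two projections are orthogonal, then one of them has finite rank or their sum has finite corank. It follows that $\mu$ is a measure. But $\mu(e)=1$, whereas $\mu(u_x.e)=0$ for all small compact $x\in(1-e)Ae$ of infinite rank.
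\end{example}

\section{Lie quasi-states}\label{SecLie}

We turn to Theorem \ref{Lie}. Let $\fg$ be a simple real Lie algebra with Cartan decomposition $\fk\oplus\mathfrak p$. Let $G$ be its connected adjoint group, acting by $x\mapsto g.x$. Fix maximal abelian subspaces $\ft\subset\fk$ and $\fa\subset\mathfrak p$. The exceptional algebras in Theorem \ref{Lie} are precisely those with $\dim\fa=1$ or $\dim\ft=1$.

The sets of elliptic and of hyperbolic elements are $G.\ft$ and $G.\fa$. Each $x\in\fg$ is the sum of commuting elliptic, hyperbolic and nilpotent parts $x_e$, $x_h$, $x_n$. So a Lie quasi-state $\zeta$ satisfies
\begin{equation}\label{Jordan}
\zeta(x)=\zeta(x_e)+\zeta(x_h)+\zeta(x_n).
\end{equation}

\subsection{The integrability condition}

\begin{proposition}\label{Frob}
Let $\zeta$ be a continuous Lie quasi-state. Let $\fs$ be $\ft$ or $\fa$, and assume $\dim\fs\geq2$. Then there are $\ell\in\fg^*$ and $\kappa\in\fs^*$ such that
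\[
\zeta(g.H)=\ell(g.H)+\kappa(H)\qquad(g\in G,\ H\in\fs).
\]
\end{proposition}

Write $\fg_\C=\fg_0\oplus\fn$, where $\fg_0$ is the centralizer of $\fs$ and $\fn=\bigoplus_{\alpha\in\Sigma}\fg_\alpha$ is the sum of the nonzero weight spaces of $\fs$. The assumption on $\dim\fs$ is used through the following lemma.

\begin{lemma}\label{Generate}
For $\alpha\in\Sigma$, the space $\fg_\alpha$ is spanned by the brackets $[\fg_\gamma,\fg_\delta]$, where $\gamma+\delta=\alpha$ and $\gamma,\delta$ are not proportional to $\alpha$. Moreover, $\fg_0=\sum_{\gamma\in\Sigma}[\fg_\gamma,\fg_{-\gamma}]$.
\end{lemma}

\begin{proof}
Let $\fn'$ be the sum of the $\fg_\gamma$ with $\gamma$ not proportional to $\alpha$. It is nonzero since $\dim\fs\geq2$. It is stable under complex conjugation and is normalized by the remaining weight spaces. So $\fn'+[\fn',\fn']$ is the complexification of a nonzero ideal, and equals $\fg_\C$. Now compare weights.
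\end{proof}

\begin{proof}[Proof of Proposition \ref{Frob}]
The functions on $G\times\fs$ of the asserted form make up a finite-dimensional space, which is closed under pointwise limits. We may therefore replace $\zeta$ by $x\mapsto\int_G\rho(g)\zeta(g^{-1}.x)\,dg$ with $\rho\in C_c^\infty(G)$. Then $\varphi(H)(g)=\zeta(g.H)$ defines a linear map $\varphi\colon\fs\to C^\infty(G,\C)$, which we extend to $\fs_\C$.

Let $\fg_\C$ act on $C^\infty(G,\C)$ by left-invariant vector fields. We have $X\varphi(H)=0$ whenever $H\in\fs$ and $[X,H]=0$. Thus $\fg_0$ annihilates $\varphi(\fs_\C)$. For $X\in\fg_\alpha$, the linear map $H\mapsto X\varphi(H)$ vanishes on $\ker\alpha$, because $\alpha$ is real or purely imaginary on $\fs$. So we can define a linear map $\varphi$ on $\fn$ by the system of equations
\begin{equation}\label{First}
X\varphi(H)=-\alpha(H)\,\varphi(X)\qquad(X\in\fg_\alpha,\ H\in\fs_\C).
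\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{Second}
X\varphi(Y)=\varphi([X,Y])\qquad(X\in\fg_\alpha,\ Y\in\fg_\beta)
\end{equation}
whenever $\alpha\in\Sigma\cup\{0\}$, $\beta\in\Sigma$ and $\alpha+\beta\neq0$. Applying $[X,Y]=XY-YX$ to $\varphi(H)$ gives the integrability condition for \eqref{First}:
\[
(\alpha+\beta)(H)\,\varphi([X,Y])=\beta(H)\,X\varphi(Y)-\alpha(H)\,Y\varphi(X).
\]
The last term is absent if $\alpha=0$. This proves \eqref{Second} if $\alpha=0$ or if $\alpha,\beta$ are linearly independent.

In the remaining case we may assume $X=[X',X'']$ with $X'\in\fg_\gamma$ and $X''\in\fg_\delta$ as in Lemma \ref{Generate}. The pairs $(\delta,\beta)$ and $(\gamma,\delta+\beta)$ are linearly independent, the latter because its sum is a nonzero multiple of $\alpha$. So $X'X''\varphi(Y)=\varphi([X',[X'',Y]])$. The same holds with $X'$ and $X''$ interchanged, and the Jacobi identity gives \eqref{Second}.

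\emph{Step 2.} Let $X\in\fg_\alpha$ and $Y\in\fg_{-\alpha}$, and put $M=[X,Y]$ and $\psi=X\varphi(Y)$. We claim that
\begin{equation}\label{Third}
Z\psi=\varphi([Z,M])\qquad(Z\in\fn).
\end{equation}
If $Z\in\fg_\gamma$ with $\gamma\neq\alpha$, apply \eqref{Second} to $Z\psi=[Z,X]\varphi(Y)+XZ\varphi(Y)$. If $Z\in\fg_\alpha$, write $Z$ as a sum of brackets by Lemma \ref{Generate}, and use the previous case followed by \eqref{Second}.

\emph{Step 3.} By Lemma \ref{Generate}, equation \eqref{Third} now has a solution $\psi_M$ for every $M\in\fg_0$. It is unique up to a constant, since $\fn$ generates $\fg_\C$. For $H\in\fs_\C$ the function $\varphi(H)$ is such a solution by \eqref{First}.

Let $W$ be spanned by the constants, $\varphi(\fn)$ and all $\psi_M$. It is finite-dimensional. By Steps 1 and 2 it is stable under $\fn$, and the map $\fg_\C\to W/\C$ given by $\varphi$ on $\fn$ and by $M\mapsto\psi_M$ on $\fg_0$ commutes with the action of $\fn$. So $W$ is a $\fg_\C$-module and this map is a homomorphism. By complete reducibility it lifts to a homomorphism $\varphi'\colon\fg_\C\to W$.

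For $Y\in\fg_\C$, all derivatives of $g\mapsto\varphi'(g^{-1}.Y)(g)$ vanish. Hence $\varphi'(Y)(g)=\ell(g.Y)$, where $\ell(Y)=\varphi'(Y)(1)$. For $H\in\fs$ the difference $\varphi(H)-\varphi'(H)$ is a constant $\kappa(H)$. Taking real parts finishes the proof.
\end{proof}

\subsection{The generic case}

Suppose that neither $\fa$ nor $\ft$ has dimension one. The functional $\kappa$ in Proposition \ref{Frob} is invariant under the normalizer of $\fs$ in $G$. For $\fs=\fa$ it therefore vanishes. For $\fs=\ft$ it vanishes on $\ft\cap[\fk,\fk]$, so it is determined by its restriction to the center of $\fk$. In particular $Q(\fg)=0$ for compact $\fg$.

For noncompact $\fg$ we obtain $\ell_h,\ell_e\in\fg^*$ such that $\zeta=\ell_h$ on $G.\fa$, and $\zeta-\ell_e$ is $G$-invariant on $G.\ft$. Let $(n,h,n^-)$ be an $\mathfrak{sl}_2$-triple and $\varepsilon>0$. Then $n\pm\varepsilon n^-$ is conjugate to $\sqrt\varepsilon\,(n\pm n^-)$, which is hyperbolic for the upper sign and elliptic for the lower sign. Letting $\varepsilon\to0$ gives $\zeta(n)=\ell_h(n)=\ell_e(n)$. By the Jacobson--Morozov theorem this holds for all nilpotent elements. These span $\fg$, so $\ell_h=\ell_e$.

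By \eqref{Jordan}, the quasi-state $\zeta-\ell_h$ is thus invariant, and it is determined by a linear functional on the center of $\fk$. This center has dimension one if $\fg$ is of Hermitian type and is trivial otherwise. In the Hermitian case there is a nonzero continuous invariant Lie quasi-state, obtained by composing the homogeneous Guichardet--Wigner quasimorphism with the exponential map \cite{EP,BH}. It is not linear, since $\fg$ has no nonzero invariant linear functional. This proves the second part of Theorem \ref{Lie}.

\subsection{The exceptional cases}

Suppose that $\fs=\R H$ is $\fa$ or $\ft$, and let $x_\fs$ denote $x_h$ or $x_e$ accordingly. The set $O=G.H\cup G.(-H)$ is a manifold of positive dimension. For an odd function $f\in C_c(O)$ put
\[
\zeta_f(x)=t\,f(y)\quad\text{if }x_\fs=ty\text{ with }t\geq0,\ y\in O.
\]
On an abelian subalgebra the map $x\mapsto x_\fs$ is linear, and its image is conjugate into the line $\fs$. Hence $\zeta_f$ is a Lie quasi-state.

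The number $t=t(x)$ is a fixed multiple of the largest real, respectively imaginary, part of an eigenvalue of $\operatorname{ad}x$. It is therefore continuous, and $\zeta_f$ is continuous wherever $t=0$. All these real, respectively imaginary, parts lie in $t(x)\Lambda$ for a fixed finite set $\Lambda$. Where $t>0$, the spectral projections of $\operatorname{ad}x$ belonging to the elements of $\Lambda$ thus depend continuously on $x$, and so does $x_\fs$. Hence $\zeta_f$ is continuous everywhere. Since $\zeta_f|_O=f$, the space $Q(\fg)$ is infinite-dimensional. This completes the proof of Theorem \ref{Lie}.

\end{document}
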